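\documentclass[12pt, a4paper]{amsart}
\usepackage[hmargin=30mm, vmargin=25mm, includefoot, twoside]{geometry}
\usepackage{amssymb, mathrsfs, xspace, enumerate}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\vareps}{\varepsilon}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\VV}{\mathscr{V}}
\newcommand{\inv}{^{-1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\centra}{\mathscr{Z}}
\newcommand{\cat}{{\upshape CAT($0$)}\xspace}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Isom}{Is}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{Periodic flats and regular elements in CAT(0) groups}
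\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a discrete group acting properly and cocompactly on a proper CAT(0) space $X$. We prove that $\Gamma$ contains $\ZZ^k$ if and only if $X$ contains a $k$-flat which is periodic under the full isometry group of $X$. Thus the maximal rank of a free abelian subgroup of $\Gamma$ depends only on $X$. If $X$ is a product of $d$ unbounded factors, then $\Gamma$ contains $\ZZ^d$ and a hyperbolic element whose axes project to lines in all factors. Geodesic completeness is not required, as Caprace and Zadnik expected.
\end{abstract}

\maketitle

Consider a discrete group $\Gamma$ acting properly and cocompactly by isometries on a proper \cat space $X$. By the flat torus theorem \cite[II.7.1]{BH}, each copy of $\ZZ^k$ in $\Gamma$ yields a $k$-dimensional flat in $X$. The converse is known as the \emph{flat closing conjecture} \cite[Section~6.B$_3$]{Gro}. It is true for symmetric spaces \cite{PR}, for real analytic manifolds \cite{BS} and for cube complexes with a factor system \cite{AH}; see also \cite{Cio} for buildings. In general it is false: Martelli \cite{Mar} recently constructed a \cat group which is not hyperbolic and contains no $\ZZ^2$. This raises the question of which flats do force abelian subgroups.

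Caprace and Zadnik \cite{CZ} addressed the flats coming from a product decomposition. Their theorem states that if $X$ is geodesically complete, then some element of $\Gamma$ is hyperbolic on every de Rham factor, so that $\Gamma$ contains $\ZZ^d$ when there are $d$ factors. They expected geodesic completeness to be superfluous, as it is for cube complexes \cite{CaSa}. We remove that hypothesis, and replace the lower bound $d$ by the exact value of the rank.

Given a group $G$ of isometries, call a flat \textbf{$G$-periodic} if its stabiliser in $G$ acts cocompactly on it. The \textbf{periodic rank} $\per(X)$ is the largest dimension of an $\Isom(X)$-periodic flat. Its definition does not involve $\Gamma$.

\begin{thm*}
\leavevmode
\begin{enumerate}[\upshape (i)]
\item The maximal rank of a free abelian subgroup of $\Gamma$ equals $\per(X)$.
\item If $X = X_1 \times \dots \times X_d$ with all $X_i$ unbounded, then there is a $\Gamma$-periodic flat of dimension $\per(X)$ of the form $F_1 \times \dots \times F_d$, where each $F_i$ is a flat of positive dimension in $X_i$.
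\end{enumerate}
\end{thm*}

Recall that a hyperbolic isometry of a symmetric space of non-compact type is \textbf{$\RR$-regular} if its axes are regular geodesics. We say that $\Gamma$ \textbf{preserves} a product decomposition if it acts componentwise. When $X$ is geodesically complete, a finite index subgroup of $\Gamma$ preserves the de Rham decomposition. Hence the following contains the results of \cite{CZ}.

\begin{cor}\label{cor:regular}
If $X$ is a product of $d$ unbounded factors, then $\Gamma$ contains $\ZZ^d$, as well as a hyperbolic element $\gamma$ whose axes project to a line in each factor.

If $\Gamma$ preserves the decomposition, then $\gamma$ is hyperbolic on each factor, and can be chosen $\RR$-regular on all factors which are symmetric spaces of non-compact type.
\end{cor}

\begin{cor}\label{cor:additive}
All discrete groups acting properly and cocompactly on $X$ have the same maximal rank of free abelian subgroups. If $\Gamma$ preserves a decomposition $X = X_1 \times \dots \times X_d$ into unbounded factors, this rank is $\per(X_1) + \dots + \per(X_d)$.
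\end{cor}

In the latter situation, flat closing therefore holds for $\Gamma$ exactly when each $X_i$ has an $\Isom(X_i)$-periodic flat of the largest dimension of a flat in $X_i$. Martelli's example shows that $\per(X)$ cannot be replaced in the theorem by the largest dimension of a flat in $X$. Of course, (i) says nothing new when $\Isom(X)$ is discrete.

Part of the argument needs no curvature hypothesis, and gives the following. We abbreviate totally disconnected locally compact to \textbf{t.d.l.c.}

\begin{prop}\label{prop:tdlc}
If a t.d.l.c.\ group has a discrete subgroup isomorphic to $\ZZ^r$, then each of its cocompact lattices contains $\ZZ^r$.

In particular, if two groups act properly and cocompactly on the same connected locally finite graph and one of them contains $\ZZ^r$, then so does the other.
\end{prop}

\medskip

As in \cite{CZ}, we start from the structure theory of Caprace and Monod. By cocompactness, there is a minimal non-empty closed convex $\Isom(X)$-invariant subset $X' \subseteq X$, and $X$ lies in a bounded neighbourhood of it. The Tits boundary is finite-dimensional \cite[Theorem~C]{K}, so $X'$ is \textbf{boundary-minimal} by \cite[Proposition~1.5]{CMST}: no smaller closed convex subset has the same boundary. Hence $\Gamma$ acts minimally on $X'$, and its fixed points at infinity lie in the boundary of the Euclidean factor \cite[Corollary~2.7]{AB}. It follows that $\Isom(X')$ fixes no point at infinity. By \cite[Theorem~1.6 and Addendum~1.8]{CMST}, there is thus a splitting
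\begin{equation}\label{eq:split}
X' = \RR^n \times M_1 \times \dots \times M_s \times Y_1 \times \dots \times Y_q
\end{equation}
with $M_i$, $Y_j$ unbounded, irreducible and non-Euclidean, and a finite index open subgroup $E \times S \times D$ of $\Isom(X')$ acting componentwise. Here $E = \Isom(\RR^n)$, the group $S = \prod S_i$ is a product of connected centre-free non-compact simple Lie groups, and $D = \prod D_j$ is a product of t.d.l.c.\ groups. We write $\rank(S)$ for the real rank.

Let us call a closed subgroup $H$ of a t.d.l.c.\ group $G$ \textbf{toral of rank $r$} if it has a compact open normal subgroup $K$ with $H/K \cong \ZZ^r$. Let $r(G)$ be the supremum of the ranks of toral subgroups. The theorem will follow from the next two statements. In both, $D$ is any t.d.l.c.\ group acting continuously, properly and cocompactly by isometries on a proper \cat space $Y$. Note that an element of $D$ is elliptic if and only if it lies in a compact subgroup; otherwise it generates a discrete copy of $\ZZ$.

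\begin{prop}\label{main}
Let $E$ and $S$ be as above and let $\Gamma$ be a cocompact lattice in $E \times S \times D$. Then $r(D)$ is finite, and $\Gamma$ contains $\ZZ^{n + \rank(S) + r(D)}$.
\end{prop}

\begin{prop}\label{prop:elliptic}
\leavevmode
\begin{enumerate}[\upshape (i)]
\item If $Y$ is unbounded, then $D$ contains a non-elliptic element.
\item A closed subgroup of $D$ consisting of elliptic elements is amenable.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of the theorem]
Set $m = n + \rank(S) + r(D)$. The action of $\Gamma$ on $X'$ has finite kernel, and a finite-by-$\ZZ^m$ group contains $\ZZ^m$. So Proposition~\ref{main}, applied to a finite index subgroup of the image of $\Gamma$, provides a subgroup $\Delta \cong \ZZ^m$ of $\Gamma$ preserving \eqref{eq:split}. In view of the flat torus theorem, (i) reduces to the inequality $\per(X) \leq m$.

Let $F$ be an $\Isom(X)$-periodic flat. The distance to $X'$ is convex and bounded on $F$, hence constant. By \cite[II.2.12]{BH}, the nearest point projection maps $F$ isometrically to a flat of $X'$, which is then $(E \times S \times D)$-periodic. We may thus assume $F \subseteq X'$. The projection of a flat to a direct factor is a flat. A flat in $M_i$ has dimension at most $\rank(S_i)$, since $M_i$ is quasi-isometric to the symmetric space of $S_i$, which has no quasi-flat of larger dimension \cite[Theorem~C]{K}. The projection $F_Y$ of $F$ to $\prod Y_j$ is $D$-periodic. The image in $\Isom(F_Y)$ of its stabiliser is closed and totally disconnected, hence discrete. By Bieberbach's theorem, the elements acting on $F_Y$ by translations form a toral subgroup of rank $\dim F_Y$. Thus $\dim F_Y \leq r(D)$ and $\dim F \leq m$. This proves (i).

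Now let $F \subseteq X'$ be an $m$-flat on which $\Delta$ acts cocompactly. As above, its projections to the factors $\RR^n$, $M_i$ and $Y_j$ have dimension at most $n$, $\rank(S_i)$ and $r(D_j)$ respectively. These numbers add up to at most $m$, because $\sum r(D_j) \leq r(D)$. So all these bounds are attained, and $F$ is the product of its projections. Moreover $\rank(S_i) \geq 1$, and $r(D_j) \geq 1$ by Proposition~\ref{prop:elliptic}(i).

We finally compare \eqref{eq:split} with the decomposition given in (ii). Fix $x \in X'$, and let $X'_i$ be the smallest closed convex subset of $X_i$ which contains $x_i$ and has boundary $\partial X_i$. It exists because any such subset contains all rays issuing from $x_i$. Likewise $X'$ contains all rays issuing from any of its points. So if $y \in X'$ and $y_i = x_i$, we stay in $X'$ upon replacing $y_i$ by any point of $X'_i$. Changing one coordinate at a time, we get $\prod X'_i \subseteq X'$. As $X'$ is boundary-minimal, equality holds and each $X'_i$ is boundary-minimal. A boundary-minimal proper \cat space with finite-dimensional boundary has a unique splitting into a Euclidean factor and irreducible non-Euclidean factors \cite[Theorem~1.9]{CMST}. Therefore each $X'_i$ is the product of a subspace of $\RR^n$ with some of the other factors of \eqref{eq:split}. Since $X'_i$ is not a point, $F$ has the form required in (ii).
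\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:regular} and~\ref{cor:additive}]
Let $F = F_1 \times \dots \times F_d$ be as in the theorem. Since $\dim F \geq d$, the group $\Gamma$ contains $\ZZ^d$. The translations of $F$ induced by $\Gamma$ form a lattice, which is not covered by finitely many proper subspaces. So some $\gamma \in \Gamma$ translates $F$ by a vector with non-zero component along each $F_i$.

If $\Gamma$ preserves the decomposition, then $\gamma$ is hyperbolic on each $X_i$, and $F_i$ is $\Isom(X_i)$-periodic. A product of periodic flats being periodic, we have
$$\per(X) = \sum \dim F_i \leq \sum \per(X_i) \leq \per(X).$$
Hence $\dim F_i = \per(X_i)$ for all $i$, and Corollary~\ref{cor:additive} follows from the theorem. If $X_i$ is symmetric of non-compact type, then $F_i$ is a maximal flat, and we can choose the translation vector so as to avoid its singular hyperplanes as well.
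\end{proof}

\medskip

The proof of Propositions~\ref{prop:tdlc}, \ref{main} and~\ref{prop:elliptic} has three steps. In the first, we use Willis' tidy subgroups to move a toral subgroup into a given lattice, up to conjugacy and a compact error. The second establishes Proposition~\ref{prop:elliptic}. Geodesic completeness enters \cite{CZ} through Alexandrov angle rigidity and the openness of point stabilisers. We show that a large scale form of angle rigidity holds without it. The third step deals with the Euclidean factor. In \cite{CZ} this factor is split off using a statement of Caprace and Monod to the effect that $\Gamma$ is virtually $\ZZ^n \times \Gamma'$. The groups of Leary and Minasyan \cite{LM} show that such a splitting need not exist; see the erratum \cite{CME}. We shall instead modify a toral subgroup of maximal rank until it no longer rotates $\RR^n$.

\bigskip

For the first step, let $G$ be a t.d.l.c.\ group, $g \in G$ and $U \leq G$ a compact open subgroup. Set
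$$U_+ = \bigcap_{j \geq 0} g^j U g^{-j}, \qquad U_- = \bigcap_{j \geq 0} g^{-j} U g^{j}, \qquad U_g = U_+ \cap U_-.$$
One says that $U$ is \textbf{tidy above} for $g$ if $U = U_+U_-$, and \textbf{tidy} for $g$ if in addition the groups $\bigcup_j g^j U_+ g^{-j}$ and $\bigcup_j g^{j} U_- g^{-j}$ are closed. For a subgroup $B \leq G$, let $\lev(B)$ be the group of those $x \in G$ such that $\{bxb\inv : b \in B\}$ is relatively compact. We write $\lev(g) = \lev(\langle g \rangle)$.

\begin{prop*}[\textbf{Existence of tidy subgroups}]
\leavevmode
\begin{enumerate}[\upshape (i)]
\item For any $g$ and $U$, the group $\bigcap_{j=0}^m g^j U g^{-j}$ is tidy above for $g$ for some $m$.
\item If $H \leq G$ is toral, then some compact open subgroup of $G$ is tidy for every element of $H$.
\end{enumerate}
\end{prop*}

\begin{proof}
For (i), see \cite[Lemma~1]{W94}. Shalom and Willis \cite[\S4]{SW}, extending \cite{W04}, prove that a group of automorphisms of $G$ has a common tidy subgroup whenever it is finitely generated nilpotent modulo a normal subgroup stabilising a compact open subgroup. This gives (ii).
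\end{proof}

The next two lemmas belong to the basic theory of tidy subgroups; compare \cite{W94} and \cite[\S4]{CRW}. We include the short proofs.

\begin{lem}\label{lem:shadow}
Let $U$ be tidy above for $g$ and let $y \in UgU$. Then there is $v \in U$ such that $y^j U = v g^j U$ for all $j \in \ZZ$. In particular $v\inv y v \in g U_g$.
\end{lem}

\begin{proof}
By compactness, it is enough to find $v \in U$ which works on any given finite interval of integers $[a,b] \ni 0$. Suppose that $v$ works on $[a,b]$. Then $y^{b+1}U = v g^b u g U$ for some $u \in U$. Write $u = u_- u_+$ with $u_\pm \in U_\pm$, so that $ugU = u_- gU$. The element $g^b u_- g^{-b}$ fixes the coset $g^jU$ for all $j \leq b$. Hence $v g^b u_- g^{-b}$ works on $[a, b+1]$. One extends to the left in the same way, using $g\inv$. Finally, $g\inv v\inv y v$ fixes all cosets $g^j U$, and thus lies in $U_g$.
\end{proof}

\begin{lem}\label{lem:return}
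Let $U$ be tidy for $g$ and let $\Omega \subseteq G$ be compact. There is $m \geq 0$ such that if $x \in U$ and $g^k x g^{-k} \in \Omega$ with $k \geq m$, then $g^j x g^{-j} \in U$ for $0 \leq j \leq k-m$.

If $U$ is tidy for all elements of a subgroup $B$, then $U \cap \lev(B) = \bigcap_{b \in B} bUb\inv$, and $\lev(B)$ is closed.
\end{lem}

\begin{proof}
The closed group $\bigcup_j g^j U_+ g^{-j}$ is an increasing union of compact subgroups, which are open in it by Baire's theorem. Its intersection with $\Omega U_-$ is therefore contained in some $g^m U_+ g^{-m}$. Write $x = x_+x_-$ with $x_\pm \in U_\pm$. We have $g^j x_- g^{-j} \in U_-$ for all $j \geq 0$. Thus $g^k x_+ g^{-k} \in \Omega U_-$, whence $g^j x_+ g^{-j} \in U_+$ for $j \leq k-m$. This proves the first assertion. The formula for $U \cap \lev(B)$ follows, and a subgroup meeting $U$ in a closed set is closed.
\end{proof}

The following lemma provides elements of a toral subgroup which play the part of regular elements in a torus. It is in the spirit of the root decomposition of \cite{W04}, but we argue directly.

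\begin{lem}\label{lem:generic}
Let $H \leq G$ be toral and let $U$ be tidy for all elements of $H$. Then there is $g \in H$ such that $U_g$ is normalised by $H$.
\end{lem}

\begin{proof}
Let $H/K = \ZZ^r$ with $K$ compact. Since $\lev(K) = G$, Lemma~\ref{lem:return} shows that $K$ normalises $U$. So $hUh\inv$ depends only on the class $a \in \ZZ^r$ of $h$; denote it by $U(a)$. For a subset $\Lambda \subseteq \ZZ^r$, put $U(\Lambda) = \bigcap_{a \in \Lambda} U(a)$. We must find $a$ with $U(\ZZ a) = U(\ZZ^r)$.

Let $a, b \in \ZZ^r$. Apply Lemma~\ref{lem:return} to representatives of $a$ and $-a$, with $\Omega = U(b) \cup U(-b)$. We obtain $m$ such that, for either choice of sign,
\begin{equation}\label{eq:return}
U \cap U(\pm(ka+b)) \subseteq U(\pm ja) \qquad \text{for } 0 \leq j \leq k-m.
\end{equation}
Set $c = (m+1)a + b$ and $P = U(\ZZ c)$. Then $P$ is normalised by the representatives of $c$. So if $P \subseteq U(\pm ia)$ for some $i \geq 0$, then $P \subseteq U(\pm(ia + c))$, and \eqref{eq:return} gives $P \subseteq U(\pm(i+1)a)$. By induction, $P \subseteq U(\ZZ a)$.

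Suppose now that $U(\ZZ a) = U(\Lambda)$ for a subgroup $\Lambda$ containing $a$. Then $P \subseteq U(\Lambda + \ZZ c) \subseteq P$, that is, $U(\ZZ c) = U(\Lambda + \ZZ b)$. Start with $a = 0$ and $\Lambda = 0$, and let $b$ run through a basis of $\ZZ^r$.
\end{proof}

We need two known facts on the Lie factors. First, a cocompact lattice in $E \times S$ meets the translation group $\RR^n$ in a lattice, and projects to a lattice in $S$ \cite{Eb}. Second, every coset of a lattice in $S$ contains an $\RR$-regular element. This is shown in the proof of \cite[Proposition~2]{CZ}, by combining \cite[Appendix]{BL} and \cite[Lemma~3.5]{PR} with Borel density. Recall also that the centraliser of an $\RR$-regular element acts properly and transitively on a maximal flat of the symmetric space. We write the elements of $E \times S \times D$ as $\gamma = (\gamma_E, \gamma_S, \gamma_D)$.

\begin{prop}\label{prop:closing}
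Let $D$ be any t.d.l.c.\ group, $H \leq D$ a toral subgroup of rank $r$, and $\Gamma$ a cocompact lattice in $E \times S \times D$. After replacing $H$ by a conjugate, there are a compact subgroup $U_0 \leq D$ normalised by $H$ and an element $\gamma \in \Gamma$ with $\gamma_D \in HU_0$ such that:
\begin{enumerate}[\upshape (i)]
\item $\Gamma$ contains a free abelian group of rank $\dim \Min(\gamma_E) + \rank(S) + r$;
\item some copy of $\ZZ^r$ in $\Gamma$ projects isomorphically onto a discrete cocompact subgroup of $HU_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $K$ be the maximal compact subgroup of $H$. Choose $U$ tidy for all elements of $H$, and $g \in H$ such that $U_0 = U_g$ is normalised by $H$. The group $W = HU_0$ is toral, with $W/KU_0 \cong \ZZ^r$. It is contained in $\lev(g)$, and it is \emph{open} there because $U_0 = U \cap \lev(g)$ by Lemma~\ref{lem:return}.

The open subgroup $E \times S \times U$ has finitely many orbits in the compact space $\Gamma \backslash (E \times S \times D)$. So there are $i<j$ and $\gamma \in \Gamma$ with $\gamma_D g^i U = g^j U$ (this pigeonhole argument also appears in \cite[\S3]{Rei}). Replacing $U$ by $g^i U g^{-i}$, which does not change $U_0$, we get $\gamma_D \in g^k U$ with $k>0$. The group $\Gamma \cap (E \times S \times U)$ projects to a cocompact lattice in $E \times S$, hence to a lattice in $S$. Multiplying $\gamma$ by one of its elements, we arrange that $\gamma_S$ is $\RR$-regular, while $\gamma_D \in U g^k U$. Note that $U_{g^k} = U_0$, since $\lev(g^k) = \lev(g)$. By Lemma~\ref{lem:shadow}, after conjugating $H$, $g$ and $U_0$ by an element of $U$, we have $\gamma_D \in g^k U_0$.

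Consider the closed subgroups
$$Q = \centra_E(\gamma_E) \times \centra_S(\gamma_S) \times W \quad \text{and} \quad Q' = \centra_E(\gamma_E) \times \centra_S(\gamma_S) \times \lev(g).$$
Then $Q$ is open in $Q'$. Moreover $\centra_\Gamma(\gamma) \leq Q'$. Indeed $\gamma_D^j \in U_0 g^{kj}$ for all $j$, so any $x \in D$ commuting with $\gamma_D$ satisfies $g^{kj} x g^{-kj} \in U_0 x U_0$.

We now use Selberg's argument for centralisers \cite{Sel}. Let $\Omega$ be a compact set with $\Gamma \Omega = E \times S \times D$. The $Q$-conjugates of $\gamma$ lie in the compact set $\{\gamma_E\} \times \{\gamma_S\} \times \gamma_D KU_0$. So if $\delta \in \Gamma$ and $\delta\Omega$ meets $Q$, then $\delta\inv \gamma \delta$ lies in a fixed compact subset of $\Gamma$, and takes only finitely many values. Thus $Q \subseteq \centra_\Gamma(\gamma)\Omega'$ for some compact set $\Omega'$, which we may take inside $Q'$. The image of $Q$ in $\centra_\Gamma(\gamma) \backslash Q'$ is therefore relatively compact. It is also closed, being an orbit of an open subgroup. Hence $\Gamma \cap Q$ is a cocompact lattice in $Q$.

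The group $Q$ acts properly and cocompactly by isometries on the Euclidean space $\Min(\gamma_E) \times \RR^{\rank(S)} \times \RR^r$, the last action being through $W/KU_0$. By Bieberbach's theorem, $\Gamma \cap Q$ has a free abelian subgroup of finite index, of the rank given in (i). This subgroup has finite index image in $W/KU_0 \cong \ZZ^r$. Any $r$ of its elements with independent images generate a group as in (ii).
\end{proof}

Proposition~\ref{prop:tdlc} is the case where $E$ and $S$ are trivial. For its second assertion, take for $D$ the automorphism group of the graph.

\bigskip

We turn to the second step, and assume again that $D$ acts continuously, properly and cocompactly on $Y$. The following lemma is our substitute for angle rigidity. Its key is Willis' theorem \cite{W95} that the elements lying in compact subgroups form a closed set. The last part of the proof is the estimate that Schillewaert \cite{Sch} derives from his uniform elliptic gap condition.

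\begin{lem}\label{lem:gap}
There is $\eta>0$ such that $\dd(y, g^2y) \leq (2-\eta)\, \dd(y,gy)$ for every elliptic $g \in D$ and every $y \in Y$ with $\dd(y,gy) \geq 1$.
\end{lem}

\begin{proof}
If $g$ is not elliptic and $U$ is tidy above for $g$, then no element of $gU$ is elliptic, by Lemma~\ref{lem:shadow}. This recovers Willis' theorem. So the elliptic elements moving some point of a given compact set by at most $1$ form a compact subset of $D$. Every compact subgroup of $D$ normalises a compact open subgroup, and is thus contained in one. Our compact subset is therefore covered by finitely many compact subgroups, each of which fixes a point. By cocompactness, there is $R$ such that $\dd(z, \Fix(g)) \leq R$ whenever $g$ is elliptic and $\dd(z,gz) \leq 1$.

Let $g$ be elliptic and $a = \dd(y,gy) \geq 1$. Let $c$ be the projection of $y$ to $\Fix(g)$ and $b = \dd(c,y)$. Some $z \in [c,y]$ satisfies $\dd(z,gz) = 1$, and then $\dd(c,z) \leq R$. Convexity of the displacement function gives $b \leq Ra$. Write $\dd(g\inv y, gy) = 2ta$ and let $w$ be the midpoint of $[g\inv y, gy]$. By the \cat inequality,
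$$b \leq \dd(c,w) + \dd(w,y) \leq \sqrt{b^2 - t^2a^2} + a\sqrt{1-t^2} \leq b - \frac{t^2a^2}{2b} + a \sqrt{1-t^2}.$$
Hence $t^2 \leq 2R\sqrt{1-t^2}$, which bounds $t$ away from $1$.
\end{proof}

Part (i) of Proposition~\ref{prop:elliptic} now follows from Swenson's recurrence argument \cite[Theorem~11]{Swe}, as in \cite{CZ}. Part (ii) uses the interchange of two blocks of a random walk, an idea due to Hou, Izeki, Ji, Karlsson and Wu \cite[Lemma~3.2]{HIJKW}, in the form given in \cite{Sch}.

\begin{proof}[Proof of Proposition~\ref{prop:elliptic}]
(i) Let $c$ be a geodesic ray. Choose $t_i \to \infty$ and $g_i \in D$ such that $g_i c(t_i)$ and $g_i c(t_i+1)$ converge. Given $\vareps>0$, take $i<j$ such that $T = t_j - t_i \geq 2$ and such that $g = g_j\inv g_i$ maps $c(t_i)$ and $c(t_i+1)$ within $\vareps$ of $c(t_j)$ and $c(t_j+1)$ respectively. The function $f(t) = \dd(g c(t_i+t), c(t_j-t))$ is convex on $[0,T]$, with $f(0) \leq \vareps$ and $f(1) \geq 2-\vareps$. So $f(T) \geq (2-2\vareps)T$. For $y = c(t_i)$ we obtain
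$$|\dd(y,gy) - T| \leq \vareps \quad\text{and}\quad \dd(y,g^2y) \geq (2-2\vareps)T - \vareps.$$
If $\vareps$ is small, then $g$ is not elliptic by Lemma~\ref{lem:gap}.

(ii) Suppose that $N \leq D$ is closed, non-amenable, and consists of elliptic elements. Passing to an open subgroup, we may assume $N$ compactly generated. It is unimodular, being a union of compact subgroups. Let $\mu$ be the normalised Haar measure on a compact open symmetric generating set containing the identity. By non-amenability, convolution by $\mu$ has norm $\sigma<1$ on $L^2(N)$, see \cite{BC}. Fix $y_0 \in Y$ and put $|x| = \dd(y_0,xy_0)$. By the \v{S}varc--Milnor lemma, $\{x \in D : |x| \leq t\}$ is covered by at most exponentially many left cosets of a fixed compact open subgroup. So its intersection with $N$ has Haar measure $O(e^{\kappa t})$ in $N$, for some $\kappa$. The Cauchy--Schwarz inequality gives
$$\mu^{*m}\{x : |x| \leq \vareps m\} = O(\sigma^m e^{\kappa \vareps m/2}),$$
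which tends to $0$ for small $\vareps>0$. Together with the subadditive ergodic theorem, this shows that $|x|/m$, for $x$ of law $\mu^{*m}$, converges in probability to some $\lambda>0$.

If $x$ and $z$ are independent of law $\mu^{*m}$, then both $xz$ and $zx$ have law $\mu^{*2m}$. Hence there are $x, z \in N$, depending on $m$, such that $|x|$ and $|z|$ are $\lambda m + o(m)$ while $|xz|$ and $|zx|$ are $2\lambda m + o(m)$. Set $g = xz$. By the \cat inequality, $xy_0$ and $z\inv y_0$ lie within $o(m)$ of the midpoints of $[y_0, gy_0]$ and $[y_0, g\inv y_0]$ respectively. These midpoints are thus at distance $|zx| + o(m)$. By convexity $|g^2| = \dd(g\inv y_0, g y_0) \geq 4\lambda m - o(m)$. For large $m$ this contradicts Lemma~\ref{lem:gap}.
\end{proof}

\bigskip

For the third step we need a way to produce new toral subgroups.

\begin{lem}\label{lem:extend}
Let $B$ be a discrete finitely generated free abelian subgroup of a t.d.l.c.\ group, and let $x \in \lev(B)$. There are a finite index subgroup $B' \leq B$, a compact open subgroup $V$ of $\lev(B)$ normalised by $B'$, and a closed subgroup $J \leq B'V$ with $JV = B'V$, such that $K = J \cap V$ is normalised by $x$ and $wxw\inv \in xK$ for all $w \in J$.
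\end{lem}

\begin{proof}
By Lemma~\ref{lem:return}, the group $L = \lev(B)$ is closed and has a compact open subgroup $V_0$ normalised by $B$. The conjugation action of $B$ on $L/V_0$ has finite orbits. Choose $m$ such that $V = \bigcap_{j=0}^m x^j V_0 x^{-j}$ is tidy above for $x$ in $L$. The elements of $B$ fixing the cosets $x^jV_0$ for $0 \leq j \leq m$ form a finite index subgroup, which normalises $V$ and has finite orbits on $L/V$. Let $B'$ be the stabiliser of $xV$ in that subgroup, and set
$$J = \{w \in B'V : w (x^j V) w\inv = x^j V \text{ for all } j \in \ZZ\}.$$
This is a closed subgroup, and $K = J \cap V = \bigcap_j x^j V x^{-j}$. For $w \in J$, left multiplication by $wxw\inv$ maps $x^jV$ to $x^{j+1}V$ for all $j$, so $wxw\inv \in xK$. Finally, let $b \in B'$. Since $bxb\inv \in xV$, Lemma~\ref{lem:shadow} provides $v \in V$ with $bx^jb\inv V = vx^jV$ for all $j$. Thus $v\inv b \in J$, and $JV = B'V$.
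\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
Let $M$ be the symmetric space of $S$. The group $\Gamma$ acts properly and cocompactly on $\RR^n \times M \times Y$. So it is finitely generated, and the ranks of its free abelian subgroups are bounded. Let $\rho(\gamma) \in \mathrm{O}(n)$ be the linear part of $\gamma_E$. Finitely generated subgroups of $\mathrm{O}(n)$ are virtually torsion-free, so we may assume that $\rho(\Gamma)$ is torsion-free. By Proposition~\ref{prop:closing}(ii), the number $r = r(D)$ is finite, and does not change if we replace $D$ by the closure of the projection of $\Gamma$. We make this replacement.

Choose a compact open subgroup $U \leq D$ such that $\Gamma \cap (1 \times 1 \times U)$ is trivial. Then $\Gamma_U = \Gamma \cap (E \times S \times U)$ embeds as a cocompact lattice in $E \times S$. Hence
$$A = \Gamma \cap (\RR^n \times 1 \times U)$$
is identified, by means of translation vectors, with a lattice in $\RR^n$. The group $\rho(\Gamma_U)$ preserves this lattice, so it is finite, hence trivial. By density, $\rho(\gamma_D u) = \rho(\gamma)$ for $\gamma \in \Gamma$ and $u \in U$ defines a locally constant homomorphism $\rho \colon D \to \rho(\Gamma)$. It is trivial on all compact subgroups.

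Among the toral subgroups of rank $r$ in $D$, choose $H$ such that the free abelian group $\rho(H)$ has minimal rank. If $\rho(H)$ is trivial, then the element $\gamma$ of Proposition~\ref{prop:closing} acts on $\RR^n$ by a translation, and part (i) of that proposition finishes the proof. We assume from now on that $\rho(H)$ is non-trivial, and seek a contradiction. By Proposition~\ref{prop:closing}(ii), we may assume that $H \cong \ZZ^r$ is discrete and is the isomorphic image of a subgroup $\widetilde H \leq \Gamma$. Then $H$ acts on $Y$ properly and by semisimple isometries. By the flat torus theorem, $\Min(H) = F \times C_0$, where $F$ is an $r$-flat on which $H$ acts as a lattice of translations, and $H$ acts trivially on $C_0$. We regard $F$ as a flat in $Y$ and fix $y_0 \in F$.

\begin{claim}\label{claim:fixed}
Every point of $\partial Y$ fixed by $H$ belongs to $\partial F$.
\end{claim}

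A ray from $y_0$ to such a point lies in $\Min(H)$, so it suffices to show that $C_0$ is bounded. The centraliser $\centra_\Gamma(\widetilde H)$ acts cocompactly on $\Min(\widetilde H) \subseteq \RR^n \times M \times Y$. This is \cite[Theorem~3.2]{Rua} for a single element, and the argument is the same in general: if $\delta \in \Gamma$ maps a point of $\Min(\widetilde H)$ into a fixed compact set, there are only finitely many possibilities for the conjugate by $\delta$ of a fixed basis of $\widetilde H$. Let $Z$ be the closure in $D$ of the projection of $\centra_\Gamma(\widetilde H)$. Then $Z$ centralises $H$ and acts cocompactly on $F \times C_0$, preserving the splitting. So the t.d.l.c.\ group $Z/H$ acts properly and cocompactly on $C_0$. If $C_0$ were unbounded, Proposition~\ref{prop:elliptic}(i) would give $z \in Z$ which is not elliptic on $C_0$. Then $\langle H, z \rangle$ would be a discrete copy of $\ZZ^{r+1}$ in $D$, which is impossible. This proves the claim.

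\smallskip

Since $\Gamma$ commensurates $A$, the group $\rho(\Gamma)$ preserves $A \otimes \QQ$. The eigenvalues of an element of $\rho(H)$ are thus algebraic numbers all of whose conjugates have modulus $1$. As $\rho(H)$ is non-trivial and torsion-free, Kronecker's theorem shows that they cannot always be algebraic integers. Hence there is a prime $p$ such that the action of $H$ on $\VV = A \otimes \QQ_p$, diagonalised over a finite Galois extension, involves a character $\chi$ for which $\alpha = -\log_p |\chi|_p$ is a non-zero homomorphism $H \to \QQ$. The character $\chi\inv$ occurs as well, because $\rho(g)$ and $\rho(g\inv)$ have the same trace. The sum of the eigenspaces whose character has absolute value $p^{\mp\alpha}$ is Galois invariant, and so defines a non-zero subspace $\VV_\pm \subseteq \VV$. For the maximum norm in an eigenbasis, we have
$$\|\rho(g) a\| = p^{\mp\alpha(g)} \|a\| \qquad (g \in H,\ a \in \VV_\pm).$$
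Write $H = B \times \langle h \rangle$ with $B = \ker \alpha$ and $\alpha(h)>0$. Since $B$ contains the kernel of $\rho|_H$, the rank of $\rho(B)$ is smaller than that of $\rho(H)$.

The projection $A \to U$ extends to a continuous homomorphism $\pi$ on the profinite completion of $A$, which contains $A_p = A \otimes \ZZ_p$ as a direct factor. If $\gamma \in \Gamma$, then $\gamma a \gamma\inv = \rho(\gamma) a$ for all $a$ in the finite index subgroup $A \cap \gamma\inv A \gamma$. By continuity, for each $g \in H$ the identity $g \pi(a) g\inv = \pi(\rho(g) a)$ holds for $a$ near $0$ in $A_p$. Choose $\vareps>0$ so small that the $\vareps$-ball of $\VV$ lies in $A_p$, and that this identity holds on it for $h^{\pm 1}$ and for a finite symmetric generating set of $B$. For $0 < t \leq \vareps$, consider the compact groups
$$P_\pm(t) = \pi(\{a \in \VV_\pm : \|a\| \leq t\}).$$
They are normalised by $B$, and $h^{\pm 1} P_\pm(t) h^{\mp 1} \subseteq P_\pm(t)$.

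Let $F_B \subseteq F$ be the affine span of $By_0$, and let $F_B \times C \subseteq Y$ be its parallel set. The elements of $\lev(B)$ have bounded displacement on $F_B$. They therefore act on $F_B \times C$ componentwise, and by translations on the first factor. This defines a continuous homomorphism $\tau \colon \lev(B) \to \RR^{r-1}$, which is trivial on compact subgroups and maps $B$ isomorphically onto a lattice. Both $H$ and $P_\pm(t)$ are contained in $\lev(B)$. We have $F = F_B \times \ell$ for a line $\ell \subseteq C$. Denote its endpoints by $\xi_\pm$, in such a way that $h$ translates $\ell$ towards $\xi_+$.

\begin{claim}\label{claim:move}
For $0<t\leq\vareps$, the group $P_+(t)$ does not fix $\xi_+$, and $P_-(t)$ does not fix $\xi_-$.
\end{claim}

By symmetry it suffices to treat $P = P_+(t)$. Suppose that $P$ fixes $\xi_+$. Since $\tau(P) = 0$, convexity gives $\dd(xh^k y_0, h^k y_0) \leq \dd(xy_0,y_0)$ for all $x \in P$ and $k \geq 0$. So the increasing union of the groups $h^{-k} P h^k$, for $k \geq 0$, lies in a compact subgroup of $D$. There is an integer $e \geq 1$ such that the $e$-th power of each element of that subgroup lies in $U$. Pick $a \in \VV_+$ with $0 < \|a\| \leq t$. Then $\pi(ea) \in h^k U h^{-k}$ for all $k \geq 0$.

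The group $\pi\inv(h^k U h^{-k})$ is open, so it is the closure of its intersection with $A$. If $\tilde h \in \widetilde H$ lifts $h$, this intersection lies in
$$\Gamma \cap (\RR^n \times 1 \times h^k U h^{-k}) = \tilde h^k A \tilde h^{-k},$$
and the translation vectors of the latter group form the lattice $\rho(h)^k A$. It follows that $\rho(h)^{-k}(ea) \in A_p$ for all $k \geq 0$. This is absurd, since $A_p$ is compact while $\|\rho(h)^{-k}(ea)\| = p^{k\alpha(h)}\|ea\|$. The claim is proved.

\smallskip

Let $N \leq \lev(B)$ be the closed subgroup generated by all $H$-conjugates of $P_+(\vareps)$ and $P_-(\vareps)$. Being topologically generated by compact groups, it is annihilated by both $\rho$ and $\tau$.

\begin{claim}\label{claim:hyp}
The group $N$ contains an element $x$ which is not elliptic.
\end{claim}

Otherwise $N$ is amenable by Proposition~\ref{prop:elliptic}(ii), and so is $N \rtimes H$. By the theorem of Adams and Ballmann \cite{AB}, this group fixes a point of $\partial C$ or preserves a flat in $C$. A fixed point in $\partial C$ must be $\xi_+$ or $\xi_-$ by Claim~\ref{claim:fixed}, contrary to Claim~\ref{claim:move}. An invariant flat contains an axis of $h$, so that $\xi_+$ lies in its boundary. The isometry group of this flat is a Lie group, and has no small subgroups. Hence $P_+(t)$ fixes the flat pointwise for small $t$, contradicting Claim~\ref{claim:move} again. This proves Claim~\ref{claim:hyp}.

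\smallskip

Apply Lemma~\ref{lem:extend} to $B$ and $x$, and set $H' = J \langle x \rangle$. The compact group $K$ is normal in $H'$, and $H'/K$ is abelian. The map $\tau$ identifies $J/K$ with the lattice $\tau(B')$, whereas $\tau(x) = 0$ and $\langle x \rangle$ is infinite and discrete. It follows that $H'/K \cong \ZZ^{r-1} \times \ZZ$, and that each compact subset of $D$ meets only finitely many cosets of $K$ in $H'$. Thus $H'$ is toral of rank $r$. As $\rho$ is trivial on $x$ and on $V$, we have $\rho(H') = \rho(B')$. This group has smaller rank than $\rho(H)$, which contradicts the choice of $H$.
\end{proof}

\end{document}
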